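\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}{Remark}

\newcommand{\tens}{\otimes}
\newcommand{\bl}{\langle}
\newcommand{\br}{\rangle}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Ri}{\mathcal R}
\newcommand{\U}{\mathcal U}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Selflessness of $C^*$-algebras with Lipschitz conjugate variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that $n\ge 2$ self-adjoint elements with Lipschitz conjugate variables
always generate a selfless $C^*$-algebra. In particular, every bounded solution
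of the Schwinger--Dyson equations in at least two variables with a polynomial
potential, convex or not, generates a simple $C^*$-algebra with a unique trace,
stable rank one and strict comparison.
\end{abstract}

\section{Introduction}

In 1998, Voiculescu \cite{V} attached to self-adjoint elements $X_1,\dots,X_n$
of a tracial von Neumann algebra their conjugate variables. When they exist,
these are the vectors $\xi_j$ of $L^2(W^*(X))$ such that
$$\bl \xi_j,p\br=\tau\tens\tau(\partial_j p)$$
for every polynomial $p$ in the $X_i$, where $\partial_j$ is the free difference
quotient. A free semicircular family has $\xi_j=X_j$. If the $\xi_j$ are the
cyclic derivatives of a polynomial $V$, one gets the Schwinger--Dyson equations,
which govern the large $d$ limit of $d\times d$ random matrices with density
proportional to $e^{-d\,\mathrm{Tr}\,V}$. They have bounded solutions for many
non convex potentials \cite{GM}.

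Dabrowski \cite{D1} proved that for $n\ge2$ the existence of conjugate variables
forces $W^*(X)$ to be a factor without property $\Gamma$. The corresponding
problem for $C^*(X)$ is to decide whether it is simple, with a unique trace,
stable rank one and strict comparison. All four properties follow from Robert's
selflessness \cite{Ro}, through which strict comparison was obtained for the
reduced $C^*$-algebras of free groups \cite{AGKP}. Here some regularity of the
$\xi_j$ is necessary (Remark \ref{sharp}), and the standard assumption is the
Lipschitz condition of \cite{D2}. It is automatic for polynomial potentials.

For potentials close to the quadratic one, Guionnet and Shlyakhtenko \cite{GS}
identified $C^*(X)$ with the $C^*$-algebra of a semicircular family, and this
was extended to a class of convex potentials in \cite{DGS}. In these cases the
problem becomes one about reduced free products, for which see \cite{HKR}.
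Amrutam, Jekel and Wasilewski \cite{AJW} obtained simplicity and uniqueness of
the trace from Lipschitz conjugate variables together with a rapid decay
assumption. By the work of Miyagawa and Speicher \cite{MS}, their theorem covers
the $q$-Gaussian $C^*$-algebras. These were then shown to be selfless by Klisse
and Pagliero \cite{KP}, and Kumar, Lu and Wang \cite{KLW} dealt with the
$q$-Araki--Woods algebras. A general solution of the Schwinger--Dyson equations
comes with neither a Fock space model nor rapid decay and, to our knowledge,
even the simplicity of its $C^*$-algebra was open.

We prove that the Lipschitz condition alone gives selflessness, and that it is
only needed for one of the variables. The method comes from Ricard's proof of
the factoriality of $q$-Gaussian algebras \cite{Ri}. He conjugates by the
Rademacher symmetries of a diffuse abelian subalgebra, and uses the Wick formula
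to turn their weak convergence to $0$ into the vanishing of the resulting
coefficients. We replace the Wick formula by an integration by parts, and we
pass from weak convergence to estimates in operator norm by taking long words in
independent Rademacher symmetries. The conclusion then follows from an averaging
argument of Ozawa \cite{O}.

\section{Preliminaries}

Throughout, $M$ is a von Neumann algebra with separable predual and a faithful
normal tracial state $\tau$. It acts on $H=L^2(M,\tau)$, where
$\bl x,y\br=\tau(x^*y)$. We regard $M$ as a subspace of $H$, and write $\hat a$
for the vector $a$ when it could be mistaken for an operator. For a projection
$P$ we put $P^\perp=1-P$.

We fix a unital $C^*$-subalgebra $B\subset M$, with weak closure $N$, and a
self-adjoint $X\in M$ such that $N$ and $X$ generate $M$. Our object of study is
$$A=C^*(B,X).$$
Let $\Pol$ be the algebra generated by $N$ and $X$, and $\overline\Pol\supset A$
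its norm closure.

The free difference quotient $\partial$ is the derivation given by
$\partial N=0$ and $\partial X=1\tens1$, for the bimodule structure
$a\cdot(x\tens y)\cdot b=ax\tens yb$. It satisfies
$(\partial\tens\id)\partial=(\id\tens\partial)\partial$. We write
$$\partial a=\sum a_{(1)}\tens a_{(2)},\qquad
a^\flat=(\id\tens\tau)\partial a,\qquad a^\sharp=(\tau\tens\id)\partial a.$$
A vector $\xi\in H$ is a conjugate variable of $X$ relative to $N$ if
$\bl\xi,p\br=\tau\tens\tau(\partial p)$ for every polynomial $p$ in $X$ with
coefficients in $N$. The Leibniz rule then gives Voiculescu's formula \cite{V}
\begin{equation}\label{adj}
\partial^*(c\tens y)=c\xi y-c^\flat y-cy^\sharp,\qquad c,y\in\Pol .
\end{equation}
It shows that $\partial$, defined at first on formal polynomials, is well defined
on $\Pol$ and closable from $H$ to $H\tens H$. The domain of its closure
$\bar\partial$ is a $\Pol$-bimodule on which the Leibniz rule still holds. We say
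that $\xi$ is \emph{Lipschitz} if it lies in this domain and
$\bar\partial\xi\in M\bar\tens M^{op}\subset H\tens H$. We assume from now on that
$X$ has a Lipschitz conjugate variable $\xi$.

\begin{rk}
This assumption will only be used through the inequality
$\|\bar\partial\xi\cdot y\|\le C\|y\|_2$ for $y\in\Pol$. Thus, for $x\in M$,
$$\Phi(x)y=(\tau(x\,\cdot\,)\tens\id)(\bar\partial\xi\cdot y)$$
defines a bounded operator $\Phi(x)$ on $H$.
\end{rk}

The role of the creation operators is played by
$$\Lambda(c)y=\partial^*(c\tens y),\qquad \ell=\Lambda(1),\qquad c,y\in\Pol .$$
By \eqref{adj} we have $\Lambda(c)=c\ell-c^\flat$. Hence
$\Lambda(X)=X\ell-1$ and, for $a,d\in\Pol$,
\begin{equation}\label{left}
a\Lambda(d)=\Lambda(ad)+\sum\tau(a_{(2)}d)\,a_{(1)} .
\end{equation}
Coassociativity gives $\partial(d^\flat)=\sum d_{(1)}\tens (d_{(2)})^\flat$ and
$\partial(y^\sharp)=\sum (y_{(1)})^\sharp\tens y_{(2)}$. Differentiating
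\eqref{adj}, we obtain
$$\bar\partial(\Lambda(d)y)=d\cdot\bar\partial\xi\cdot y
+\sum d_{(1)}\tens\Lambda(d_{(2)})y+\sum\Lambda(d)y_{(1)}\tens y_{(2)} .$$
We take the scalar product with $c\tens z$. The last sum contributes
$$\sum\bl\partial c,d\tens y_{(1)}\br\bl z,y_{(2)}\br
=\sum\tau(c_{(1)}^*d)\,\bl\Lambda(c_{(2)})z,y\br,$$
where $c_{(1)}^*$ stands for $(c_{(1)})^*$. So, as sesquilinear forms on $\Pol$,
\begin{equation}\label{gram}
\Lambda(c)^*\Lambda(d)=\Phi(c^*d)+\sum\tau(c^*d_{(1)})\Lambda(d_{(2)})
+\sum\tau(c_{(1)}^*d)\Lambda(c_{(2)})^* .
\end{equation}
Computations of this kind are due to Dabrowski \cite{D2} and Mai \cite{Mai}. In
particular $\ell^*\ell=\Phi(1)$, so $\ell$ and all the $\Lambda(c)$ extend to
bounded operators on $H$. Their adjoints are given by
\begin{equation}\label{ann}
\Lambda(c)^*\hat a=\sum\tau(c^*a_{(1)})\,\hat a_{(2)},\qquad a\in\Pol .
\end{equation}

Combining \eqref{left} and \eqref{gram}, we get our substitute for the Wick
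formula: for $a,c,d\in\Pol$,
\begin{equation}\label{wick}
\Lambda(c)^*a\Lambda(d)=\Psi_{c,d}(a)+\sum\tau(c^*a_{(1)})\Lambda(a_{(2)}d)
+\sum\tau(a_{(2)}d)\Lambda(c)^*a_{(1)},
\end{equation}
where, for $x\in M$,
$$\Psi_{c,d}(x)=\Phi(c^*xd)+\sum\tau(c^*xd_{(1)})\Lambda(d_{(2)})
+\sum\tau(c_{(1)}^*xd)\Lambda(c_{(2)})^* .$$

We denote by $\Ri$ the algebraic right ideal of $B(H)$ generated by the
$\Lambda(c)$, $c\in\Pol$. For each projection $P\in\Ri$ we fix a finite
expression $P=\sum_i\Lambda(c_i)T_i$ and set
$$\Psi_P(x)=\sum_{i,j}T_i^*\Psi_{c_i,c_j}(x)T_j .$$

\begin{rk}\label{bessel}
Since $\tau$ is a trace, there is a bounded operator $\Theta:H\to H\tens H$ such
that $\Psi_P(x)y=(\tau(x\,\cdot\,)\tens\id)(\Theta y)$. With $C_P=\|\Theta\|$,
Bessel's inequality gives, for any finite family $(x_j)$ in $M$ and any $y\in H$,
$$\sum_j\|\Psi_P(x_j)y\|^2\le C_P^2\,\big\|[\tau(x_i^*x_j)]_{i,j}\big\|\,\|y\|^2 .$$
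In particular $\|\Psi_P(x)\|\le C_P\|x\|_2$.
\end{rk}

\begin{rk}\label{proj}
Given $T_1,\dots,T_p\in\Ri$ and $\eps>0$, there is a projection $P\in\Ri$ with
$\|P^\perp T_i\|\le\eps$ for all $i$. It suffices to take the spectral projection
of $\sum T_iT_i^*$ for $[\eps^2,\infty)$.
\end{rk}

We shall rely on the following results. All free products are reduced.
\begin{itemize}
\item $(A,\tau)$ is selfless if and only if, for some ultrafilter $\U$ and some
$(D,\kappa)$ with $D\ne\C$ and faithful GNS representation, the diagonal
embedding of $A$ extends to a state preserving embedding of $(A,\tau)*(D,\kappa)$
into $(A^\U,\tau^\U)$ \cite[Theorem 2.6]{Ro}. In that case $A$ is simple, $\tau$
is its only tracial state, and $A$ has stable rank one and strict comparison with
respect to $\tau$ \cite[Section 3]{Ro}.
\item The universal $C^*$-algebra generated by $A$ and an isometry $S$ with
$S^*aS=\tau(a)$ for $a\in A$ is the free product of $(A,\tau)$ and of the Toeplitz
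algebra $\mathcal T=C^*(S)$ with its vacuum state; see \cite[Section 5]{O} and
\cite[Section 4.6]{BO}.
\item If $M$ is a $II_1$ factor, its tracial ultrapower $M^\omega$ contains a Haar
unitary which is free from $M$ \cite{P}.
\end{itemize}

\begin{rk}\label{oz}
The first two points yield Ozawa's criterion \cite{O}. Suppose that for every
finite subset $F$ of the unit ball of $A$ and every $\eps>0$ there are $x\in A$ and
$S\in B(H)$ with
$$\|x-S-S^*\|\le\eps,\qquad \|S^*aS-\tau(a)\|\le\eps,\qquad \|S^*\hat a\|\le\eps
\qquad(a\in F).$$
Then $(A,\tau)$ is selfless. Indeed, along a cofinal ultrafilter $\U$ on the pairs
$(F,\eps)$ we get an isometry $S\in B(H)^\U$ with $S^*aS=\tau(a)$ and
$S+S^*\in A^\U$, hence a $*$-homomorphism $\pi:A*\mathcal T\to B(H)^\U$. The
monomials $a_0Sa_1\cdots Sa_pS^*a_{p+1}\cdots S^*a_{p+r}$ span a dense subspace.
Those with $p+r>0$ are killed by the free product state, and also by the
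ultrapower of the vector state at $\hat1$. So $\pi$ preserves the states, and is
therefore injective. Its restriction to $A*C^*(1,S+S^*)$ takes values in $A^\U$.
\end{rk}

\section{The main result}

We keep the notation of the previous section. No nuclearity, exactness or
simplicity is required of $B$.

\begin{thm}\label{main}
Assume that $N=B''$ is diffuse and that $X$ has a Lipschitz conjugate variable
relative to $N$. Then $(C^*(B,X),\tau)$ is selfless.
\end{thm}

\begin{cor}\label{lip}
Let $X_1,\dots,X_n$, $n\ge2$, be self-adjoint elements of a tracial von Neumann
algebra, with conjugate variables $\xi_1,\dots,\xi_n$. If $\xi_n$ is in the domain
of $\bar\partial_n$ and $\bar\partial_n\xi_n\in W^*(X)\bar\tens W^*(X)^{op}$, then
$C^*(1,X_1,\dots,X_n)$ is selfless. In particular it is simple, has a unique
tracial state, stable rank one and strict comparison.
\end{cor}

\begin{cor}\label{sd}
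The same conclusions hold whenever $n\ge2$ and, for some polynomial $V$ with cyclic
derivatives $\mathcal D_jV$,
$$\tau\big(\mathcal D_jV(X)\,p(X)\big)=\tau\tens\tau\big(\partial_jp(X)\big)$$
for all $j$ and all polynomials $p$.
\end{cor}

\begin{proof}[Proof of the corollaries]
The projection of $\xi_1$ on $L^2(W^*(X_1))$ is a conjugate variable for $X_1$
alone, so the law of $X_1$ has no atom \cite{V}. Thus
$B=C^*(1,X_1,\dots,X_{n-1})$ has a diffuse weak closure $N$. Both sides of the
relation defining $\xi_n$ are separately weak$^*$ continuous in the coefficients of
a monomial in $X_n$, so $\xi_n$ is a conjugate variable of $X_n$ relative to $N$.
It is Lipschitz because $\partial$ extends $\partial_n$, and the theorem applies.
In Corollary \ref{sd}, $\xi_n$ is a polynomial, so $\partial_n\xi_n$ is a finite
sum of elementary tensors.
\end{proof}

\begin{rk}\label{sharp}
Corollary \ref{lip} fails if the $\xi_j$ are only assumed to be in $L^p$ for all
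$p<\infty$. Let $g(t)=(1-\log t)^{-1}\in L^\infty[0,1]$, let $S_1,S_2$ be standard
semicircular elements such that $g,S_1,S_2$ are free, and put $X_j=gS_jg$. With
$g_\eps=g+\eps$, we have
$$\tau(g_\eps^{-1}S_jg_\eps^{-1}p)=\sum\tau(g_\eps^{-1}p_{(1)}g)\,
\tau(gp_{(2)}g_\eps^{-1}),\qquad\text{where }\ \partial_jp=\sum p_{(1)}\tens p_{(2)} .$$
Letting $\eps\to0$, we see that $\xi_j$ is the conditional expectation of
$g^{-1}S_jg^{-1}$ on $W^*(X)$, which is in every $L^p$, $p<\infty$. However
$\|X_j1_{[0,\eps]}(g)\|\le2\eps$. So $C^*(1,X_1,X_2)$ has a state vanishing on
$X_1^2$ and $X_2^2$, and such a state is a character. We do not know what happens
when the $\xi_j$ are merely bounded.
\end{rk}

\begin{proof}[Proof of the theorem]
Our goal is to build the operators of Remark \ref{oz}.

\step{1. Rademacher unitaries.}
As $N$ is diffuse, it contains a unital trace preserving copy of $L^\infty[0,1]$.
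Let $\mathcal Q_k$ be the set of its $2^k$ dyadic projections of trace $2^{-k}$,
and
$$E_k(y)=\sum_{q\in\mathcal Q_k}qyq,\qquad y\in M .$$
Note that $E_k$ preserves $\Pol$ and that $E_lE_k=E_l$ for $l\ge k$. Consider the
random symmetries $r_{n,k}=\sum_{q\in\mathcal Q_k}\epsilon_{n,q}\,q$ ($n\ge0$,
$k\ge1$), where the $\epsilon_{n,q}$ are independent uniform signs. For $x,y\in M$
and $r=r_{n,k}$,
\begin{gather*}
\E|\tau(xr)|^2=\sum_q|\tau(xq)|^2\le2^{-k}\|x\|_2^2,\\
\E|\tau(xryr)-\tau(xE_k(y))|^2\le2\sum_{q\ne q'}\|q'xq\|_2^2\,\|qyq'\|_2^2
\le2^{1-k}\|y\|^2\|x\|_2^2 .
\end{gather*}
Let $x_k$ be a given product of fixed elements of $M$ and of symmetries $r_{m,k}$
with $m\ne n$. It is bounded and independent of $r_{n,k}$. Summing the above
estimates over $k$, we get that almost surely
$$\tau(x_kr_{n,k})\to0\qquad\text{and}\qquad
\tau(x_kr_{n,k}yr_{n,k})-\tau(x_kE_k(y))\to0 .$$
We fix a realization for which this holds for all $n$ and all such products, when
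$y$ and the fixed elements run over a countable $\|\cdot\|_2$-dense subset of the
unit ball of $M$. By density, it then holds for arbitrary elements of $M$. Finally,
by Kaplansky's theorem, we choose unitaries $u_{n,k}\in B$ with
$\|u_{n,k}-r_{n,k}\|_2\le1/k$.

From now on the index $k$ is dropped from $u_{n,k}$, and all limits are taken as
$k\to\infty$. We call the $u_n$ \emph{letters}. A \emph{word} is a product
$$u_{n_0}^{\pm1}a_1u_{n_1}^{\pm1}\cdots a_pu_{n_p}^{\pm1},\qquad p\ge0,$$
whose coefficients $a_i\in\overline\Pol$ do not depend on $k$. It is \emph{simple}
if the $n_i$ are distinct. A \emph{segment} of a word is a subproduct which begins
and ends with a letter. What we have just proved implies:

\begin{itemize}
\item[(W)] A word tends weakly to $0$ if some letter occurs in it exactly once, or
if some letter $u_n$ occurs exactly twice, in a segment $u_nbu_n^*$ such that
$E_{k_0}(b)=0$ for some $k_0$.
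\end{itemize}

\step{2. $M$ is a factor.}
This is the argument of \cite{Ri}; in the setting of Corollary \ref{lip} the fact
is in \cite{D1}. Let $\zeta=\partial^*(c\tens y)$ with $c,y\in\Pol$. The bounded
sequence $u_0\zeta u_0^*$ tends weakly to $0$ in $H$, because for $p\in\Pol$
$$\bl p,u_0\zeta u_0^*\br=\bl\partial p,u_0c\tens yu_0^*\br
=\sum\tau(p_{(1)}^*u_0c)\,\tau(p_{(2)}^*yu_0^*)\to0 .$$
If $z$ is central, we deduce that $\tau(z\zeta)=\tau(zu_0\zeta u_0^*)=0$. Now
\eqref{adj} gives
$$\partial^*(X\tens y)-\partial^*(1\tens yX)=X(\ell y)-(\ell y)X-y+\tau(y) .$$
Multiplying by $z$ and taking the trace, we get $\tau(zy)=\tau(z)\tau(y)$ for all
$y\in\Pol$, so $z$ is a scalar. Since $N$ is diffuse, $M$ is of type $II_1$.

\step{3. From weak convergence to norm convergence.}
Let $P\in\Ri$ be a projection. We claim that, for a simple word $f$ and $a\in A$,
\begin{equation}\label{near}
\mathrm{dist}(fP,\Ri)\to0\qquad\text{and}\qquad\|Pf\hat a\|\to0 .
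\end{equation}
We also claim that
\begin{equation}\label{norm}
\|PfP-\Psi_P(f)\|\to0
\end{equation}
in each of the following cases, where $b\in\overline\Pol$:
\begin{itemize}
\item[(i)] $f$ is a simple word;
\item[(ii)] $f=gbg^*$, where $g$ is a simple word;
\item[(iii)] $f=gbh^*$, where $g$ and $h$ are simple words which both end with
$u_n$, and $E_{k_0}(b)=0$ for some $k_0$.
\end{itemize}

By norm approximation, we may assume that $a$ and all the coefficients are in
$\Pol$. In case (iii), an approximation $b_0\in\Pol$ of $b$ is to be replaced by
$b_0-E_{k_0}(b_0)$. Since $\partial$ kills the letters, $\partial f$ is a sum of a
fixed number of tensors $f_{(1)}\tens f_{(2)}$, each obtained by cutting one
coefficient. So $f_{(1)}$ is a proper initial segment of $f$ followed by a fixed
element, and $f_{(2)}$ is a fixed element followed by a proper final segment.

All these segments tend weakly to $0$ by (W). Indeed, in cases (i) and (ii) the
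outermost letter of $f$ that they contain occurs only once in them. In case (iii),
either they are simple, or they contain $u_nbu_n^*$ and no other occurrence of
$u_n$. Hence $\tau(c^*f_{(1)})\to0$ and $\tau(f_{(2)}d)\to0$ for all $c,d\in\Pol$.
The operators $f_{(1)}$ and $\Lambda(f_{(2)}d)=f_{(2)}d\ell-(f_{(2)}d)^\flat$ stay
bounded. So \eqref{norm} follows from \eqref{wick}, and the first half of
\eqref{near} follows from \eqref{left}. For the second half, we write
$P=\sum T_i^*\Lambda(c_i)^*$ and apply \eqref{ann} to $fa$. Cutting $a$ only adds
terms involving the segment $f$ itself, which also tends weakly to $0$.

\step{4. A unitary which moves $Q^\perp H$.}
Let $v=e^{itX}\in A$, where $t>0$ is so small that $t\le\|\ell\|$ and
$\|\ell\|\,\|v-1-itX\|\le t/4$. This is possible because
$\ell^*X=1+\Lambda(X)^*$ forces $\ell\ne0$. Say that a projection $Q\in\Ri$ is
\emph{large} if $\|Q^\perp\ell\|\le t/8$ and $\|Q^\perp\Lambda(X)\|\le1/8$. For
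such a $Q$ and a unit vector $y\in Q^\perp H$, the identity
$$\ell^*v=it+\ell^*+it\Lambda(X)^*+\ell^*(v-1-itX)$$
gives $\|\ell^*vy\|\ge t/2$. On the other hand
$\|\ell^*vy\|\le\|\ell\|\,\|Qvy\|+t/8$. Therefore every large $Q$ satisfies
\begin{equation}\label{rho}
\|Q^\perp vQ^\perp\|\le\rho,\qquad\text{where }\
\rho=\Big(1-\frac{9t^2}{64\|\ell\|^2}\Big)^{1/2}<1 .
\end{equation}

\step{5. An estimate for long products.}
For $i\le j$, put
$$G_{j,i}=u_jvu_{j-1}v\cdots vu_i .$$
In this step $k$ is fixed, and we only use that $v$ and the $u_j$ are unitaries.

\smallskip
\emph{Given $C\ge1$ and $\eps>0$, there is an integer $K=K(\rho,C,\eps)$ with the
following property. Let $Q$ be a projection satisfying \eqref{rho} and
\begin{equation}\label{h1}
\sum_{j=i}^K\|QG_{j,i}z\|^2\le C^2\|z\|^2\qquad(0\le i\le K,\ z\in QH).
\end{equation}
If $y,y'$ are vectors of norm at most $1$ such that
\begin{equation}\label{h2}
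\sum_{j=0}^K\|QG_{j,0}\,y\|^2\le C^2\qquad\text{and}\qquad
\sum_{i=0}^K\|QG_{K,i}^*\,y'\|^2\le C^2,
\end{equation}
then $|\bl y',G_{K,0}\,y\br|\le\eps$.}
\smallskip

Choose $p\ge1$ with $\rho^p\le\eps/2$, then an integer $L$ such that
$\delta=(p+1)C/\sqrt L\le\eps/(4p)$, and set $K=pL$. For $0\le n\le p$ we construct
an index $i_n\le nL$ and a vector $z_n$ with
\begin{gather*}
\|z_n\|\le\min(1,\rho^n+n\delta),\qquad
\Big(\sum_{j=i_n}^K\|QG_{j,i_n}z_n\|^2\Big)^{1/2}\le(n+1)C,\\
|\bl y',G_{K,0}\,y\br-\bl y',G_{K,i_n}z_n\br|\le n\delta .
\end{gather*}
We start with $i_0=0$ and $z_0=y$. Suppose this is done for some $n<p$. Since
$(n+1)^2+1\le(p+1)^2$, one of the $L$ indices $j$ with $i_n\le j<i_n+L$ satisfies
$$\|QG_{j,i_n}z_n\|^2+\|QG_{K,j+1}^*\,y'\|^2\le\delta^2 .$$
Put $x=G_{j,i_n}z_n$, $i_{n+1}=j+1$ and $z_{n+1}=Q^\perp vx$. Then
$\|z_{n+1}\|\le\|x\|\le1$, and $\|z_{n+1}\|\le\rho\|z_n\|+\delta$ by \eqref{rho}.
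For $j+1\le j'\le K$,
$$G_{j',j+1}z_{n+1}=G_{j',i_n}z_n-G_{j',j+1}Qvx .$$
The second property for $z_{n+1}$ follows from \eqref{h1} applied to $z=Qvx$. The
third one follows by taking $j'=K$, as
$|\bl y',G_{K,j+1}Qvx\br|\le\|QG_{K,j+1}^*y'\|\le\delta$. For $n=p$ we obtain
$|\bl y',G_{K,0}\,y\br|\le\rho^p+2p\delta\le\eps$.

\step{6. Two consequences.}
Let $Q\in\Ri$ be large and $\eps>0$. Take $C=C_Q+1$, $K=K(\rho,C,\eps)$ and
$G=G_{K,0}$. For fixed $i$, the words $G_{j,i}$ ($i\le j\le K$) are simple, and
their Gram matrix in $H$ tends to the identity by (W). So \eqref{norm} and Remark
\ref{bessel} show that \eqref{h1} holds for large $k$.

By \eqref{near}, we can fix such a $k$ for which all the operators $G_{j,0}^*Q$ and
$G_{K,i}Q$ are at distance less than $1/(K+1)$ from $\Ri$. By Remark \ref{proj}
there is a projection $P\in\Ri$ such that $P^\perp G_{j,0}^*Q$ and
$P^\perp G_{K,i}Q$ all have norm at most $1/(K+1)$. Then \eqref{h2} holds for all
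unit vectors $y,y'\in P^\perp H$. This proves the first consequence:

\begin{itemize}
\item[(A)] For every $\eps>0$ there are a unitary $g\in A$ and a projection
$P\in\Ri$ such that $\|P^\perp gP^\perp\|\le\eps$.
\end{itemize}

We let $k$ vary again. Let $b\in\overline\Pol$ with $\|b\|\le1$, and let $G'$ be a
copy of $G$ written with $K+1$ new letters. Let $h=bG'^*$, or else $h=bG^*$ with
the extra assumption that $E_{k_0}(b)=0$ for some $k_0$. The words
$f_j=G_{j,0}h$ fall under case (i) or case (iii) of Step 3. Moreover
$\|f_j\|_2\le1$, and for $j<j'$
$$\tau(f_j^*f_{j'})=\tau(G_{j',0}\,bb^*\,G_{j,0}^*)\to0,$$
since $u_{j'}$ occurs only once. By \eqref{norm} and Remark \ref{bessel}, for large
$k$ the first half of \eqref{h2} holds with $y=hz$, for all unit vectors $z\in QH$.
In the same way, the simple words $G_{K,i}^*$ give the second half for all unit
vectors $y'\in QH$. Hence $\|QGhQ\|\le\eps$ for large $k$.

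Now, given a projection $P\in\Ri$, Remark \ref{proj} provides a large $Q$ with
$\|Q^\perp P\|\le\eps$, and then $\|PGhP\|\le\|QGhQ\|+2\eps$. As the names of the
letters play no role, we have the second consequence:

\begin{itemize}
\item[(B)] For every projection $P\in\Ri$ and every $\eps>0$ there is $K$ such that
the following holds. If $G,G'$ are copies of $G_{K,0}$ with disjoint sets of
letters and $b\in\overline\Pol$, then $\limsup\|PGbG'^*P\|\le\eps\|b\|$. If
$E_{k_0}(b)=0$ for some $k_0$, then also $\limsup\|PGbG^*P\|\le\eps\|b\|$.
\end{itemize}

\step{7. Many translates of $P$.}
\emph{Let $P\in\Ri$ be a projection, $F$ a finite subset of the unit ball of $A$,
$m\ge1$ and $\eta>0$. There are unitaries $w_1,\dots,w_{2m}\in A$ such that, for all
$a\in F$ and all $i,j$,}
\begin{equation}\label{orth}
\|Pw_i^*aw_jP-\delta_{ij}\tau(a)P\|\le\eta\qquad\text{\emph{and}}\qquad
\|Pw_i^*\hat a\|\le\eta .
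\end{equation}

By Step 2 and Popa's theorem, there is a Haar unitary $W\in M^\omega$ free from $M$.
Then $W^*MW$ is free from $M$, so
$$\Big\|\sum_{q\in\mathcal Q_{k_0}}qW^*(a-\tau(a))Wq\Big\|_2^2
=2^{-k_0}\|a-\tau(a)\|_2^2\le2^{-k_0}\qquad(a\in F).$$
We take $k_0$ large, lift $W$ to a sequence of unitaries of $M$ and use Kaplansky's
theorem. This gives a unitary $w\in A$ such that, for all $a\in F$,
$$w^*aw=\tau(a)+b_1+b_2,\qquad b_1=E_{k_0}(w^*aw)-\tau(a),\qquad
C_P\|b_1\|_2\le\eta/4 .$$
Here $b_1,b_2\in\overline\Pol$, $\|b_2\|\le2$ and $E_{k_0}(b_2)=0$.

Take $K$ as in (B) for $\eps=\eta/4$, and let $G_1,\dots,G_{2m}$ be copies of
$G_{K,0}$ with pairwise disjoint sets of letters. Put $w_i=wG_i^*\in A$. For
$i\ne j$, (B) gives $\limsup\|Pw_i^*aw_jP\|\le\eta/4$. For $i=j$,
$$Pw_i^*aw_iP-\tau(a)P=PG_ib_1G_i^*P+PG_ib_2G_i^*P .$$
The upper limit of the norm of the first term is at most $C_P\|b_1\|_2\le\eta/4$,
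by case (ii) of \eqref{norm} and Remark \ref{bessel}. That of the second term is at
most $\eta/2$, by (B). Finally $\|Pw_i^*\hat a\|\to0$ by \eqref{near}. So
\eqref{orth} holds as soon as $k$ is large enough.

\step{8. Averaging.}
We conclude as Ozawa does for groups \cite{O}. Let $F$ be a finite subset of the
unit ball of $A$ containing $1$, let $m\ge1$ and $\eta=m^{-2}$. Take $g$ and $P$ as
in (A) with $\eps=\eta$, and then $w_1,\dots,w_{2m}$ as in \eqref{orth}. Write
$i'=2m+1-i$ and
$$g_i=g,\quad s_i=Pg\quad(i\le m),\qquad\qquad
g_i=g^*,\quad s_i=Pg^*P^\perp\quad(i>m).$$
Then $s_i=Ps_i$ is a contraction and $\|g_i-s_i-s_{i'}^*\|\le\eta$. We define
$$x=\frac1{\sqrt{2m}}\sum_{i=1}^{2m}w_ig_iw_{i'}^*\in A,\qquad
S=\frac1{\sqrt{2m}}\sum_{i=1}^{2m}w_is_iw_{i'}^*\in B(H).$$
We have $\|x-S-S^*\|\le\sqrt{2m}\,\eta$. For $a\in F$, \eqref{orth} gives
$\|S^*\hat a\|\le\sqrt{2m}\,\eta$ and
$$\|S^*aS-\tau(a)D\|\le2m\eta,\qquad\text{where }\
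D=\frac1{2m}\sum_{i=1}^{2m}w_{i'}s_i^*s_iw_{i'}^* .$$

It remains to see that $D$ is close to $1$. For a unit vector $y$, we have
$\|P^\perp gy\|\le\|Py\|+\eta$. So for $i\le m$,
$$1-s_i^*s_i=g^*P^\perp g\le P+3\eta .$$
For $i>m$, we have $1-s_i^*s_i=P+P^\perp gP^\perp g^*P^\perp\le P+\eta^2$. By
\eqref{orth} with $a=1$,
$$\Big\|\sum_iw_iPw_i^*\Big\|=\big\|[Pw_i^*w_jP]_{i,j}\big\|\le1+2m\eta .$$
Thus $0\le1-D\le\frac1{2m}+4\eta$. All the errors tend to $0$ as $m\to\infty$, and
Remark \ref{oz} shows that $(A,\tau)$ is selfless.
\end{proof}

\end{document}
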